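# Local Simulation, Perfect Sampling, and Subquadratic Counting for Spin Systems with Bounded Influence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an exact simulation method for Gibbs distributions on arbitrary graphs of bounded degree. Earlier methods that draw one spin in constant time require slow volume growth or weak interactions. We show that, for permissive spin systems, such a method exists if and only if the total influence on a vertex is bounded under every conditioning. The method writes the error of a local approximation as a polynomial in unknown marginals and represents each term exactly by boundedly many recursive draws. It yields perfect samples in time $O(n)$ and approximates the partition function in time $O(n^{2-c})$ for a constant $c>0$. The results cover the hard-core model at every fugacity below the uniqueness threshold, matchings at every activity, and colorings with $q\ge(11/6-\varepsilon_0)\Delta$ colors. We also prove that bounded total influence implies strong spatial mixing and coupling independence. For the hard-core model, we extend the sampler so that its cost does not depend on the degree.

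## 1. Introduction

Loss networks, random-access wireless systems, and lattice gases consist of many components that interact along the edges of a graph. Their equilibrium laws are Gibbs distributions, and simulation is the main tool for studying them. The standard test case is the hard-core model, which gives an independent set $I$ the weight $\lambda^{|I|}$. On graphs with $n$ vertices and maximum degree $\Delta$, its partition function can be approximated in polynomial time when
$$\lambda<\lambda_c(\Delta):=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}}\approx \frac e\Delta$$
(Weitz 2006). For $\lambda>\lambda_c(\Delta)$ this is impossible unless $\mathrm{NP}=\mathrm{RP}$ (Sly and Sun 2014). Below the threshold, Glauber dynamics gives an approximate sample in $O(n\log n)$ steps (Chen et al. 2021). Annealing then estimates the partition function in time $\tilde O(n^2)$ (Štefankovič et al. 2009).

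Recent work pursues three stronger goals: drawing one spin exactly in constant time, drawing a whole configuration exactly in linear time, and counting in subquadratic time. Anand and Jerrum (2022) achieved the first two under strong spatial mixing on graphs of subexponential growth. On general graphs, their method handles the hard-core model for $\lambda<1/(\Delta-1)$. Liu et al. (2025) gave local samplers for soft constraints and for colorings with $q\ge65\Delta$. Coupling from the past samples whole colorings for $q\ge(2.5+o(1))\Delta$ (Ding et al. 2025). Anand et al. (2025) obtained subquadratic counting for $\lambda=O(\Delta^{-3/2-c})$. Chen et al. (2026) connected this problem to local sampling and reached $\lambda<1/(\Delta-1)$.

These results leave open whether the three goals can be reached throughout the uniqueness regime. The obstacle is volume growth. A recursive sampler rarely needs the spins at distance $L$, but when it does, there may be exponentially many of them.

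Our starting point is an idea that Cao, Hu, and Hu (2026) used for distortion risk measures. They observed that a polynomial in unknown probabilities is exactly the expectation of a function of a fixed number of simulation outputs, so bias can be removed without growing batches. The principle goes back to Halmos (1946). We apply it to the *error* of a local approximation of a marginal. This error is a polynomial in other marginals and their errors, and the sampler being constructed can itself supply the required outputs. The number of recursive calls is then governed by total influence instead of volume.

We prove that bounded total influence is necessary and sufficient for constant-time local sampling, and that it implies the other two goals. This settles the question for the hard-core model and improves both ranges for colorings. We also show that bounded total influence is equivalent to coupling independence, the condition under which Chen et al. (2025) obtained deterministic counting. These comparisons are with the work known to us, and we cannot exclude overlap with very recent preprints.

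Several ingredients are borrowed. Calling the recursion only with small probability is due to Anand and Jerrum (2022). Revealing a sphere in random order is from Chen et al. (2025). Tracking covariances under random conditioning is standard (Chen and Eldan 2022), as is solving a linear system by a random walk (Forsythe and Leibler 1950). Sharing work among runs of a local sampler is due to Chen et al. (2026), and truncating one to count deterministically is due to Feng et al. (2023). The new steps are the recursion for the error and the proof that bounded total influence must decay with distance.

Section 2 fixes the model. Section 3 presents the characterization, the algorithm, and examples, and Section 4 states the guarantees. Section 5 treats unbounded degrees, and Section 6 concludes. Proofs are in the Appendix.

## 2. Problem Setting

Let $G=(V,E)$ have $n$ vertices and maximum degree at most $\Delta\ge3$. A spin system gives $x\in[q]^V$ the weight
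$$w(x)=\prod_{v\in V}a_v(x_v)\prod_{uv\in E}a_{uv}(x_u,x_v).$$
Its partition function is $Z=\sum_xw(x)$, and its Gibbs distribution is $\mu=w/Z$.

**Assumption 1.** Every factor takes values in $\{0\}\cup[b,1]$, where $b>0$. The system is *permissive*: for every vertex $v$ and every assignment to its neighbors, some spin at $v$ makes all factors containing $v$ positive.

A *pinning* $\sigma$ assigns spins to a subset of $V$ so that no factor contained in that subset vanishes. The other vertices are *free*. By permissiveness, every pinning extends greedily to a configuration of positive weight. Thus the conditional law $\mu^\sigma$ is well defined, and we write $\mu^\sigma_v$ for its marginal at $v$.

A spin $c$ is *allowed* at a free vertex $u$ if the extension $\sigma[u\to c]$ is a pinning. Section A shows that
$$\mu_u^\sigma(c)\ge\beta:=b^{(\Delta+1)^2}q^{-\Delta-1}\qquad\text{for every allowed }c.\tag{1}$$

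For $X\sim\mu^\sigma$, we measure the influence between two vertices by
$$K^\sigma(v,u)=\sum_{a,c\in[q]}\big|\operatorname{Cov}(\mathbf 1\{X_v=a\},\mathbf 1\{X_u=c\})\big|.$$
This is symmetric in $u,v$ and vanishes if either is pinned. Write $\|\cdot\|$ for the $\ell_1$ norm. For free $u$ we have $K^\sigma(v,u)=\sum_c\mu_u^\sigma(c)\|\mu_v^{\sigma[u\to c]}-\mu_v^\sigma\|$. Hence
$$\|\mu_v^{\sigma[u\to c]}-\mu_v^\sigma\|\le K^\sigma(v,u)/\beta\qquad\text{for every allowed }c.\tag{2}$$

**Assumption 2 (Bounded total influence).** There is $C\ge1$ such that $\sum_{u\in V}K^\sigma(v,u)\le C$ for every pinning $\sigma$ and every vertex $v$.

This is the row-sum form of spectral independence (Anari et al. 2020).

A *local sampler* receives a free vertex $v$ and returns a spin with law exactly $\mu_v^\sigma$. It reads $\sigma$ through *probes*, each of which reveals whether one vertex is pinned and to which spin. Probes, neighbor lookups, real arithmetic, and uniform random numbers have unit cost. Until Section 5, all constants depend only on $q,\Delta,b,C$, which the algorithm knows.

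## 3. Spin Systems with Bounded Total Influence

A standard approximation of $\mu_v^\sigma$ extends $\sigma$ greedily, by a fixed rule, to all free vertices at distance $L$ from $v$. It then computes the marginal at $v$ by enumeration inside the ball. Denote the result and its error by
$$\hat\mu_v^\sigma\qquad\text{and}\qquad d_v^\sigma:=\mu_v^\sigma-\hat\mu_v^\sigma.$$
For fixed $L$ the cost is constant, but the bias disappears only as $L$ grows. The following result says exactly when the bias can be removed at constant cost.

**Proposition 1.** *Consider a family of systems satisfying Assumption 1 with common $q,\Delta,b$. The following are equivalent, with all constants uniform over the family.*

*(a) Assumption 2 holds.*

*(b) Some local sampler makes a bounded expected number of probes.*

*(c) Some local sampler has a running time with an exponential tail.*

*(d) The sum of $K^\sigma(v,u)$ over all $u$ at distance at least $r$ from $v$ decays exponentially in $r$, uniformly in $\sigma$ and $v$.*

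*(e) Coupling independence holds: if two pinnings of the same set differ at one vertex, their conditional laws can be coupled with bounded expected Hamming distance.*

### 3.1. Local Simulation

Fix a second radius $\ell$ with $2\le\ell<L$. Given $\sigma$ and a free vertex $v$, let $S$ be the set of free vertices at distance $\ell$ from $v$, and let $m=|S|$. Draw $X\sim\mu^\sigma$ and reveal its spins on $S$ in uniformly random order. This gives pinnings $\tau_0=\sigma,\tau_1,\dots,\tau_m$. Let $S_k$ be the set of vertices of $S$ that are free under $\tau_k$.

Once the sphere is pinned, the approximation is exact, so $\mu_v^\sigma=\mathbb E\,\hat\mu_v^{\tau_m}$. Telescoping gives
$$d_v^\sigma=\sum_{k=0}^{m-1}\mathbb E\big[\hat\mu_v^{\tau_{k+1}}-\hat\mu_v^{\tau_k}\big].$$
Let $D_u^\tau$ be the matrix with columns $\hat\mu_v^{\tau[u\to c]}-\hat\mu_v^\tau$, indexed by the spins $c$ allowed at $u$. Let $|D_u^\tau|$ be its largest column norm. Conditioning on $\tau_k$ and substituting $\mu_u^\tau=\hat\mu_u^\tau+d_u^\tau$ yields
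$$d_v^\sigma=\sum_{k=0}^{m-1}\frac1{m-k}\,\mathbb E\sum_{u\in S_k}\Big(\underbrace{D_u^{\tau_k}\hat\mu_u^{\tau_k}}_{\text{computable residual}}+\underbrace{D_u^{\tau_k}d_u^{\tau_k}}_{\text{linear in another error}}\Big).\tag{3}$$

Given the order, the probability of each value of $\tau_k$ is a product of $k$ unknown marginals. Thus (3) is a polynomial identity, and each of its terms is represented exactly by $k$ draws of single spins and at most one unbiased draw of an error. Algorithm 1 evaluates one randomly selected term.

**Algorithm 1** (Local simulation). The inputs are the radii $\ell,L$ and constants $\eta,s>0$. Every call uses fresh randomness.

$\mathrm{Sample}(\sigma,v)$:

1. With probability $1-\eta/\beta$, return a spin drawn from $\hat\mu_v^\sigma$.
2. Otherwise set $Y=\mathrm{Error}(\sigma,v)$ and return a spin drawn from $\hat\mu_v^\sigma+\beta Y$.

$\mathrm{Error}(\sigma,v)$, which returns a vector with mean $d_v^\sigma/\eta$:

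1. If $m=0$, return $0$.
2. Select at most one pair. For each $0\le k<m$, the pair (residual, $k$) has probability $1/(2m)$ and the pair (linear, $k$) has probability $s/(m-k)$. If none is selected, return $0$.
3. Set $\tau=\sigma$. Repeat $k$ times: choose a free $u\in S$ uniformly and replace $\tau$ by $\tau[u\to\mathrm{Sample}(\tau,u)]$.
4. In the residual case, choose a free $u\in S$ uniformly and return $(2m/\eta)D_u^\tau\hat\mu_u^\tau$.
5. In the linear case, select a free $u\in S$ with probability $|D_u^\tau|/s$ and return $D_u^\tau\,\mathrm{Error}(\tau,u)/|D_u^\tau|$. If none is selected, return $0$.

The spins pinned in Step 3 are released when the call returns.

The two radii have separate roles. The inner radius $\ell$ makes the linear terms small. The outer radius $L$, chosen afterwards, makes $\eta$ so small that the draws in Step 3 rarely recurse.

### 3.2. Examples of Application

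Assumption 2 holds whenever $\sum_u\|\mu_u^{\sigma[v\to a]}-\mu_u^{\sigma[v\to a']}\|$ is bounded uniformly in $\sigma$, $v$, and allowed $a,a'$. Each result cited below provides such a bound.

**Example 1 (Two-spin systems).** Chen et al. (2023) proved the bound for antiferromagnetic two-spin systems that are strictly inside the tree uniqueness region for all degrees up to $\Delta$. This includes the hard-core model for every $\lambda<\lambda_c(\Delta)$. For $\lambda>\lambda_c(\Delta)$, nonuniqueness on the tree contradicts Lemma 2 below. Proposition 1 then rules out a local sampler with bounded expected probes.

**Example 2 (Matchings).** Weighted matchings form a hard-core model on the line graph. Chen et al. (2021) proved the bound for every fixed activity and maximum degree.

**Example 3 (Colorings).** Chen et al. (2025) established coupling independence, and hence the bound, for proper $q$-colorings with $q\ge(11/6-\varepsilon_0)\Delta$, where $\varepsilon_0\approx10^{-5}$. They also did so for $q\ge1.809\Delta$ when $\Delta\ge125$.

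## 4. Theoretical Analysis

Assumptions 1 and 2 are in force throughout this section.

### 4.1. Decay of Influence

Assumption 2 does not say where the influence on a vertex is located. The first lemma shows that it is concentrated nearby.

**Lemma 1.** *There is a constant $R$ such that, for all $\sigma$, $v$, and integers $r\ge0$,*
$$\sum_{u:\ \operatorname{dist}(v,u)\ge r}K^\sigma(v,u)\le J(r):=C\,2^{-\lfloor r/R\rfloor}.$$

**Lemma 2 (Strong spatial mixing).** *If a pinning $\tau$ extends $\sigma$ by pinning the free vertices at distance $r\ge1$ from $v$, then*
$$\|\mu_v^\tau-\mu_v^\sigma\|\le\omega(r):=(1+r\ln\Delta)J(r)/\beta.$$

### 4.2. Exactness and Running Time

Since $\omega(r)\to0$, we can choose $\ell\ge2$ with $\omega(\ell)\le1/8$. Put $N=\Delta^\ell$, and choose $L>\ell$ with $\omega(L)\le\beta/(32N^2)$. Set
$$\eta=8N\omega(L),\qquad s=J(\ell)/\beta+2N\omega(L).\tag{4}$$

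**Theorem 1 (Local simulation).** *With these parameters, $\mathrm{Sample}(\sigma,v)$ has law exactly $\mu_v^\sigma$. There are constants $A$ and $\theta\in(0,1)$ such that its running time exceeds $t$ with probability at most $A\theta^t$.*

**Theorem 2 (Perfect sampling and counting).** *There is a constant $c>0$ such that the following hold for every $\varepsilon\in(0,1)$.*

*(a) An exact sample from $\mu$ can be drawn in time $O(n)$, both in expectation and with probability at least $1-e^{-n}$.*

*(b) With probability at least $3/4$, $Z$ can be estimated within a factor $1\pm\varepsilon$ in expected time $O\big(n\,(n/\varepsilon^2)^{1-c}\big)$.*

*(c) $Z$ can be approximated within a factor $1\pm\varepsilon$ deterministically in time $(n/\varepsilon)^{O(1)}$.*

## 5. Extension to Unbounded Degrees

Algorithm 1 enumerates configurations on a ball, so its cost grows quickly with $\Delta$. For the hard-core model, the local approximation can itself be represented exactly by random draws, and enumeration becomes unnecessary. Here we also give unit cost to logarithms, rounding, adjacency tests, and finding the $i$th smallest neighbor of a vertex.

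**Theorem 3.** *Fix $\delta\in(0,1)$, and let $0<\lambda\le(1-\delta)\lambda_c(\Delta)$. Given membership access to an induced subgraph $H$ of $G$, the state of any vertex in the hard-core model on $H$ can be drawn exactly in expected time $O_\delta(1)$. A whole configuration can be drawn exactly in expected time $O_\delta(n)$. The constants do not depend on $\Delta$.*

When the average degree grows, the second bound is sublinear in the number of edges.

## 6. Conclusions

For permissive spin systems of bounded degree, bounded total influence characterizes constant-time exact local simulation. It also yields linear-time perfect sampling and subquadratic counting. The contribution is theoretical: our constants are very large, the exponent $c$ is very small, and we report no numerical experiments. It remains open whether $c$ can be kept bounded away from zero near the threshold, and whether Theorem 3 extends to colorings.

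## Appendix

### A. Proofs of (1) and Lemmas 1 and 2

**Proof of (1).** Take a positive-weight configuration extending $\sigma$, and set its spin at $u$ to $c$. Reassign the free neighbors of $u$ one at a time, each by permissiveness. The result extends $\sigma$ and has positive weight. At most $(\Delta+1)^2$ factors have changed, and the map is at most $q^{\Delta+1}$-to-one. This gives (1). ∎

**Proof of Lemma 1.** Let $J^*(r)$ be the maximum of the left side over $\sigma$ and $v$. It suffices to find a constant $R$ with $J^*(R+r)\le J^*(r)/2$ for all $r\ge0$. Fix $\sigma$ and a free vertex $v$.

*Step 1: Revealing one spin.* Let $z$ be free under $\tau$, and let $X\sim\mu^\tau$. Write $\Gamma_{vu}(a,c)$ for the covariances that define $K^\tau(v,u)$. The law of total covariance gives
$$\Gamma_{vu}(a,c)=\mathbb E\operatorname{Cov}\big(\mathbf 1\{X_v=a\},\mathbf 1\{X_u=c\}\mid X_z\big)+\sum_{i\text{ allowed}}\frac{\Gamma_{vz}(a,i)\,\Gamma_{zu}(i,c)}{\mu_z^\tau(i)}.$$
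Summing absolute values and using (1), we obtain
$$K^\tau(v,u)\le\mathbb E\,K^{\tau[z\to X_z]}(v,u)+\beta^{-1}K^\tau(v,z)K^\tau(z,u).\tag{5}$$
This also holds for $u=z$.

*Step 2: A revealing process.* Define the annuli
$$A_j=\{u:2^j\le\operatorname{dist}(v,u)<2^{j+1}\},\qquad j\ge1.$$
Draw $X\sim\mu^\sigma$. During phase $j$, reveal the free vertices of $A_j$ using independent exponential clocks of rate one. The phase lengths are deterministic and are specified in Step 3. Let $\sigma_t$ be the pinning at time $t$, and set
$$I_U(t)=\mathbb E\sum_{u\in U}K^{\sigma_t}(v,u).$$
Let $y_j(t)$ be the integral of $I_{A_j}$ from the start of phase $j$ to time $t$. Apply the generator of this finite-state process and use (5). During phase $j$,
$$I_U'(t)\ge-\beta^{-1}y_j'(t)\,\max_{\tau,\ z\in A_j}\ \sum_{u\in U}K^\tau(z,u).\tag{6}$$

*Step 3: Choice of the phases.* Put
$$T=\ln(2\Delta^2),\qquad M=9C/\beta,\qquad\gamma=(\beta/8)e^{-MT}.$$
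*Interrupt* phase $j$, and begin the next phase, as soon as $I_{A_j}(t)\ge My_j(t)+\gamma$. If a phase lasts for time $T$ without interruption, end the process. This rule involves only expectations, so the phase lengths are deterministic. Let $y_j$ be the final value of $y_j(t)$.

During an interrupted phase $j$, the influence of $A_1\cup\dots\cup A_{j-1}$ falls by at most $(C/\beta)y_j$, by (6). At the end of that phase, the influence of $A_j$ is at least $My_j+\gamma$. By induction, after $j$ interrupted phases,
$$C\ \ge\ I_{A_1\cup\dots\cup A_j}\ \ge\ \frac{8C}\beta\sum_{i\le j}y_i+j\gamma.$$
Hence at most $C/\gamma$ phases are interrupted, and their $y_i$ sum to at most $\beta/8$.

In the last phase, $y_j'\le My_j+\gamma$. Grönwall's inequality gives $y_j\le\gamma e^{MT}=\beta/8$. Therefore
$$\sum_jy_j\le\beta/4.\tag{7}$$
All annuli used lie at distance less than $R:=2^{\lfloor C/\gamma\rfloor+2}$ from $v$.

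*Step 4: The last phase usually separates $v$ from distant vertices.* Let $h=2^j\ge2$ be the inner radius of the last annulus. A path from $v$ to distance $2h$ contains a path of $h$ vertices inside that annulus, starting at distance $h$. There are at most $\Delta^{2h}$ such shorter paths. Each remains entirely free with probability at most $e^{-Th}$.

So, except with probability $2^{-h}\le1/4$, pinned vertices separate $v$ from all vertices at distance at least $R$. On that event, the Markov property makes their influence on $v$ zero.

Now take $U=\{u:\operatorname{dist}(v,u)\ge R+r\}$. At the end of the process, $I_U\le J^*(r)/4$. The maximum in (6) is at most $J^*(r)$ throughout. By (7),
$$I_U(0)\le J^*(r)/4+J^*(r)/4.\qquad∎$$

**Proof of Lemma 2.** Add the new pins of $\tau$ to $\sigma$ in uniformly random order. Suppose $k$ pins remain. By (2) and Lemma 1, the next pin changes the marginal at $v$ by at most $J(r)/(\beta k)$ in expected norm. The sphere has at most $\Delta^r$ vertices, and $\sum_{k\le\Delta^r}1/k\le1+r\ln\Delta$. The triangle inequality completes the proof. ∎

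### B. Proof of Theorem 1

Write $\omega=\omega(L)$. Lemma 2 gives $\|d_u^\tau\|\le\omega$ for every pinning $\tau$ and free vertex $u$.

*Step 1: The selection probabilities are valid.* By (2), $|D_u^\tau|\le K^\tau(v,u)/\beta+2\omega$. Lemma 1 and (4) then give
$$\sum_{u\in S\text{ free}}|D_u^\tau|\le s,\qquad \sum_{k<m}\frac s{m-k}\le\omega(\ell)+2N^2\omega\le\frac14,\qquad\frac{N\eta}\beta\le\frac14.\tag{8}$$

*Step 2: The outputs are valid.* Call a vector *admissible* for $(\sigma,v)$ if it has norm at most one, sums to zero, and vanishes at spins that are not allowed.

The law of total probability gives $\sum_c\mu_u^\tau(c)\mu_v^{\tau[u\to c]}=\mu_v^\tau$, so $\|D_u^\tau\mu_u^\tau\|\le2\omega$. Also $\|D_u^\tau d_u^\tau\|\le2\omega$, because $|D_u^\tau|\le2$. Thus $\|D_u^\tau\hat\mu_u^\tau\|\le4\omega$, and the output in Step 4 of $\mathrm{Error}$ has norm at most $8N\omega/\eta=1$. Step 5 does not increase the norm.

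Every column of $D_u^\tau$ sums to zero and vanishes at spins that are not allowed. By induction on the call tree, every returned vector $Y$ is admissible. The approximation $\hat\mu_v^\sigma$ is a marginal under an extension of $\sigma$ that pins no new neighbor of $v$. By (1), $\hat\mu_v^\sigma+\beta Y$ is therefore a distribution on the allowed spins.

*Step 3: Running time.* The children of an $\mathrm{Error}$ call are the $\mathrm{Error}$ calls it makes, directly or through $\mathrm{Sample}$. By (8), the call tree is dominated by a Galton–Watson tree with offspring law
$$\operatorname{Bernoulli}(1/4)+\operatorname{Binomial}(N,\eta/\beta).$$
This law has mean at most $1/2$ and is bounded by $N+1$. The tree has more than $t$ nodes only if its first $t$ nodes have at least $t$ children in total. By Hoeffding's inequality, this has probability at most $\exp(-t/(2(N+1)^2))$.

Each call does constant work on a ball of radius $L+\ell+1$. This proves the tail bound.

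*Step 4: Exactness.* Fix $t$. Replace each $\mathrm{Error}$ call in generation $t$ by an oracle that returns the true vector $d/\eta$, which is admissible.

Suppose the children of a call have the correct means. Then each of its $\mathrm{Sample}(\tau,u)$ calls has law
$$\hat\mu_u^\tau+\frac\eta\beta\cdot\beta\cdot\frac{d_u^\tau}\eta=\mu_u^\tau.$$
Hence Step 3 generates $\tau_k$ with the law used in (3). The residual and linear cases contribute the two parts of (3), each divided by $\eta$. So the call itself has the correct mean.

By induction, the modified sampler is exact. It agrees with Algorithm 1 unless generation $t$ is reached, which has probability at most $2^{-t}$. Letting $t\to\infty$ proves the theorem. ∎

### C. Proof of Theorem 2

**(a)** Sample the vertices in turn, adding each result to the pinning. The chain rule gives exactness. By Theorem 1, there is a constant $\zeta>0$ such that each running time $T_i$ satisfies $\mathbb E[e^{\zeta T_i}\mid\text{past}]\le2$. Markov's inequality applied to $e^{\zeta\sum_iT_i}$ gives the tail bound.

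**(b)** Construct a positive-weight configuration $x$ greedily. Let $p_i$ be the probability that vertex $i$ has spin $x_i$, given that the earlier vertices agree with $x$. Then
$$Z=\frac{w(x)}{\prod_ip_i},\qquad p_i\ge\beta.$$

Fix $i$, and say that a run of $\mathrm{Sample}$ *succeeds* if it returns $x_i$. Each random choice in a run has at most $B$ outcomes, for a constant $B\ge2$. A run with $Q$ choices takes time $O(Q)$, and $\mathbb P(Q>t)\le\pi:=A\theta^t$.

Enumerate all outcomes of the first $t$ choices, with their probabilities, in time $O(tB^t)$. Let $p_i^0$ be the probability of succeeding within these choices.

In a *trial*, select each unfinished sequence with its probability divided by $\pi$, and continue the selected run to its end. If no sequence is selected, the trial fails. A trial succeeds with probability $(p_i-p_i^0)/\pi$. Using binary search for the selection, its expected cost is
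$$O\big(t+\mathbb E[Q\,\mathbf 1\{Q>t\}]/\pi\big)=O(t).$$

Put $M=32n/(\beta\varepsilon)^2$, and perform $\lceil M\pi^2\rceil$ independent trials. Let $\tilde p_i$ equal $p_i^0$ plus $\pi$ times the fraction of successes. Then $\mathbb E\tilde p_i=p_i$ and $\operatorname{Var}\tilde p_i\le1/M$.

With independent estimates for different $i$, the relative variance of $\prod_i\tilde p_i$ is at most
$$\Big(1+\frac1{\beta^2M}\Big)^n-1\le\frac{\varepsilon^2}{16}.$$
By Chebyshev's inequality, the product has relative error at most $\varepsilon/2$ with probability at least $3/4$. On that event, $w(x)/\prod_i\tilde p_i$ is within a factor $1\pm\varepsilon$ of $Z$.

The expected cost per vertex is $O(tB^t+tM\theta^{2t})$. Taking $t=\lceil\ln M/\ln(B/\theta^2)\rceil$ makes this $O(M^{1-c})$ for any
$$0<c<\frac{2\ln(1/\theta)}{\ln(B/\theta^2)}.$$

**(c)** Choose $t=O(\ln(2n/\varepsilon))$ so that $\pi\le\beta\varepsilon/(2n)$. Then $(1-\varepsilon/(2n))p_i\le p_i^0\le p_i$. Output $w(x)/\prod_ip_i^0$. ∎

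### D. Proof of Proposition 1

Lemma 1 gives (a)⇒(d), and Theorem 1 gives (a)⇒(c). The implications (d)⇒(a) and (c)⇒(b) are immediate.

**(b)⇒(a).** For a free vertex $u\ne v$, run the sampler on $\sigma$ and on $\sigma[u\to c]$ with the same random numbers. The outputs agree unless the first run probes $u$. Hence $K^\sigma(v,u)\le2\,\mathbb P_\sigma(u\text{ is probed})$. Sum over $u$ and use $K^\sigma(v,v)\le2$.

**(e)⇒(a).** By convexity,
$$K^\sigma(v,u)\le\sum_{a,a'}\mu_v^\sigma(a)\mu_v^\sigma(a')\,\|\mu_u^{\sigma[v\to a]}-\mu_u^{\sigma[v\to a']}\|.$$
For each pair $a,a'$, the sum of these norms over $u$ is at most twice the expected Hamming distance of any coupling.

**(a)⇒(e).** Fix a system. Let $W\le n$ be the largest optimal expected Hamming distance over pairs of pinnings that differ at one vertex. Take such a pair, differing at $v$. Reveal the free vertices at distance $\ell$ in random order, coupling each spin maximally, and stop at the first disagreement.

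By (2) and Lemma 1, a step with $k$ vertices remaining disagrees with probability at most $J(\ell)/(\beta k)$. So some disagreement occurs with probability at most $\omega(\ell)\le1/8$.

If none occurs, couple the spins outside the ball identically. If one occurs at $u$, the two current pinnings differ only at the nonadjacent vertices $u$ and $v$. Changing one of these spins gives an intermediate pinning, so the remaining cost is at most $2W$. Thus $W\le\Delta^{\ell+1}+W/4$, which bounds $W$. ∎

### E. Proof of Theorem 3

A *$p$-coin* is a draw from $\operatorname{Bernoulli}(p)$. We use the linear Bernoulli factory of Huber (2016). Given $a>1$ and $\xi\in(0,1)$ with $ap\le1-\xi$, it produces an $ap$-coin from at most $9.5a/\xi$ independent $p$-coins on average. For $a\le1$, thinning one coin suffices.

Put $\kappa=\lambda\Delta$. Since $\lambda_c(\Delta)\le4/(\Delta-2)$, we have $\lambda_c\le4$ and $\kappa\le12$.

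*Step 1: The recursion of Weitz (2006).* For a node $z=(H,v)$, let $x_z$ be the probability that no neighbor of $v$ is occupied in the model on $H-v$. Then $v$ is occupied in $H$ with probability $p(x_z)$, where $p(y)=\lambda y/(1+\lambda y)$.

Let $u_1<u_2<\cdots$ be the neighbors of $v$ in $G$. The $i$th child of $z$ is $z_i=(H-v-u_1-\dots-u_{i-1},u_i)$. It is *null*, with value $0$, if $u_i$ does not exist or is not in $H$. The chain rule gives
$$x_z=F(x_{z_1},\dots,x_{z_\Delta}),\qquad F(y)=\prod_{i=1}^\Delta(1+\lambda y_i)^{-1}\in[e^{-12},1].$$
Every node other than the root has at most $D=\Delta-1$ nonnull children. Membership at depth $j$ takes $O(j+1)$ adjacency tests along the path.

On nonnull nodes, define the truncations $x^{(0)}=1$ and $x^{(k+1)}=F(x^{(k)})$. Put $x^{(\infty)}=x$.

*Step 2: Contraction.* We use the potential of Li et al. (2013) and include the calculation. Consider a nonroot node with child values $y_i$. Set $p_i=p(y_i)$ and $p_*=p(F(y))$, and define $t$ by $(1-t)^D=F(y)=\prod_i(1-p_i)$.

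Concavity of $a\mapsto\sqrt{1-e^{-a}}$ gives $\sum_i\sqrt{p_i}\le D\sqrt t$. Put $\rho=\lambda_c(1-t)^D$. As a function of $t$, the quantity $\rho(D^2t-1)$ has maximum $1$, attained at $t=1/D$. Hence $D^2t\rho/(1+\rho)\le1$. Since $\rho\le4$, we also have $p_*\le(1-\delta/5)\rho/(1+\rho)$. Therefore
$$\sum_i\sqrt{p_*p_i}\le\alpha:=\sqrt{1-\delta/5}.$$
At the root, the same sum is at most $\kappa$.

Iterate $F$ for $k$ levels, starting from values in $[e^{-12},1]$ at the nonnull nodes. Along a path with values $y_0,\dots,y_k$, the derivative is
$$(-1)^k\,\frac{y_0}{y_k}\sqrt{\frac{p(y_k)}{p(y_0)}}\ \prod_{j=1}^k\sqrt{p(y_{j-1})p(y_j)}.$$
So the gradient has $\ell_1$ norm at most $A_0\alpha^k$, for an absolute constant $A_0$. By the mean value theorem, $|x^{(k)}-x^{(k')}|\le A_0\alpha^k$ for $k\le k'\le\infty$. This difference is nonnegative when $k$ is even.

*Step 3: Exact representations.* Let $G_i$ be independent geometric variables on $\{0,1,\dots\}$ with mean $\lambda$. Since $\mathbb E(1-y_i)^{G_i}=(1+\lambda y_i)^{-1}$, we can flip a coin for any consecutive product of these factors. Flip $G_i$ independent $y_i$-coins for each $i$, and succeed if all show zero.

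This uses at most $\kappa$ coins on average. Geometric skipping finds the nonzero $G_i$ in expected time $O(1)$. In particular, an $x^{(k)}$-coin visits $O(13^k)$ nodes on average.

Telescoping gives
$$F(y)-F(y')=-\sum_i\lambda(y_i-y_i')\prod_{h\le i}(1+\lambda y_h)^{-1}\prod_{h\ge i}(1+\lambda y_h')^{-1}.$$
Iterating this identity, for even $j\le k\le k'\le\infty$, yields
$$x_z^{(k)}-x_z^{(k')}=\sum_{z'}W(z,z')\big(x_{z'}^{(k-j)}-x_{z'}^{(k'-j)}\big).\tag{9}$$
The sum is over nonnull descendants $j$ levels below $z$, and $W\ge0$ is the product of the displayed weights.

A *trial* chooses $j$ uniform child indices and flips the corresponding product coins. It succeeds if the path is nonnull and all these coins show one. It therefore succeeds with endpoint $z'$ with probability $\kappa^{-j}W(z,z')$.

*Step 4: The sampler.* Choose an even $\ell$ with $A_0\alpha^\ell\le1/8$. For a large even $L$, put
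$$\omega=A_0\alpha^L,\qquad\eta=4\omega,\qquad d=x^{(L)}-x,\qquad r=x^{(L)}-x^{(L+\ell)}.$$
Both $d$ and $r$ lie in $[0,\omega]$. Identity (9) with $(j,k,k')=(\ell,L+\ell,\infty)$ gives
$$d_z=r_z+\sum_{z'}W(z,z')d_{z'}.\tag{10}$$
Each one-level weight in (10) is at most $e^{\kappa\omega}$ times the corresponding absolute derivative at $x$. Hence, for large $L$,
$$s_z:=\sum_{z'}W(z,z')\le e^{12\ell\omega}/8\le1/4.$$

Identity (9) with $(j,k,k')=(L,L,L+\ell)$ gives a $\kappa^{-L}r_z$-coin: run one trial and, if it succeeds at $z'$, flip a $(1-x_{z'}^{(\ell)})$-coin. The factory turns this into a $(2r_z/\eta)$-coin, since $2r_z/\eta\le1/2$. Only truncated values are involved.

We now define two mutually recursive coins.

- **The $(d_z/\eta)$-coin.** With probability $1/2$, return a $(2r_z/\eta)$-coin. Otherwise apply the factory to the trials for (10) to flip a $2s_z$-coin. If it shows zero, return zero. If it shows one, repeat fresh trials until one succeeds at some $z'$, and return a $(d_{z'}/\eta)$-coin.
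- **The $x_z$-coin.** With probability $\eta$, return the complement of a $(d_z/\eta)$-coin. Otherwise use the factory to flip a $\big((1-x_z^{(L)})/(1-\eta)\big)$-coin, and return its complement.

The last factory call is valid with $\xi=e^{-12}/2$ once $\eta\le e^{-12}/2$. If the recursive calls are exact, the first coin is exact by (10). The second then shows zero with probability $d_z+1-x_z^{(L)}=1-x_z$.

*Step 5: Cost.* Replace the error coins in generation $t$ by exact oracles. By induction, all coins above them are exact.

An error coin uses $O(1+\kappa^\ell)$ trials for (10) on average. This includes the repeated trials, which begin with probability $s_z$ and then number $\kappa^\ell/s_z$ on average. By Wald's identity, an error coin directly requests at most $N_\ell$ $x$-coins on average, where $N_\ell$ does not depend on $L$ or $\Delta$.

Choose $L$ so that also $N_\ell\eta\le1/4$. An error coin then has at most $s_z+N_\ell\eta\le1/2$ children on average. Generation $j$ has expected size at most $2^{-j}$, and each of its calls costs $O_\delta(j+1)$ on average.

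The oracles are thus reached with probability at most $2^{-t}$, and the expected cost is $O_\delta(1)$ uniformly in $t$. Letting $t\to\infty$ proves termination, exactness, and the same cost bound. Step 3 converts $x_z$-coins into a $p(x_z)$-coin.

To draw a whole configuration, sample the remaining vertices in order. Delete each sampled vertex, and delete its neighbors if it is occupied. The expected deletion cost per vertex is $O(1+\lambda\Delta)=O(1)$. ∎
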